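# Singular Fano threefolds and extensions of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth polarized K3 surfaces of genus $g\geq 11$ and Clifford index $>2$ are extendable. They are the specializations of anticanonical sections of smooth Fano threefolds, of suitably polarized double covers of rational surfaces, and of suitably polarized quartics and plane cubic fibrations. We then answer Totaro's question of which K3 surfaces satisfy Bott vanishing; the property depends only on the Picard lattice. These results come from a structure theorem for Fano threefolds with canonical Gorenstein singularities cut out by quadrics: such a threefold is smoothable, or is obtained by unprojection from a short list of polarized threefolds. As a further application, every Fano threefold with canonical Gorenstein singularities of genus $g\geq 11$ is rational or is a smooth cubic. This bound is sharp.

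---

Let $X\subset\mathbf P^{g+1}$ be an anticanonically embedded Fano threefold with canonical Gorenstein singularities, cut out by quadrics. (The other Fano threefolds with these singularities are listed in [JR, PCS].) Our starting point is that if $X$ is not smoothable, then it has a non-cDV point or a line of singular points (Theorem 2.1). The hyperplanes through this point or line cut out uniruled surfaces. This is enough to reconstruct $X$ from a $\mathbf P^1$-bundle, a fibration in surfaces of minimal degree, or a $\mathbf Q$-Fano threefold of index greater than $1$ (Theorem 3.1). Earlier structure results assume that $X$ is terminal [Na], that $-K_X$ has no movable decomposition [Mu], or that the degree is close to its maximum $72$ [P2, Ka].

Our main application is to the extension problem for a polarized K3 surface $(S,L)$ of genus $g\geq11$ and Clifford index $>2$. By [CDS], which builds on [ABS], $S$ is extendable if and only if $H^1(S,T_S(-L))\neq0$. It remained to find the surfaces for which this happens. There are none for $g>37$ by [P2], the sections of smooth Fano threefolds are described in [Be], and the case of Picard number one is settled in [CLM, To, CD1, CD2]. In particular, Ciliberto and Dedieu [CD1] show that a general sextic double plane, polarized by the curves of degree $k\geq4$, is extendable exactly for $k\leq 6$, although it is a section of no smooth Fano threefold. Theorem 5.2 solves the problem for all Picard numbers. Double covers of rational surfaces account for everything outside the Mori–Mukai list, apart from one construction with quartics and plane cubic fibrations.

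Totaro [To] asked which K3 surfaces satisfy Bott vanishing. He settled the case of Picard number one. He also showed that, when there is an elliptic curve of small degree, the vanishing of $H^1(S,\Omega^1_S(L))$ for a given $L$ can depend on the singular fibres of the pencil. Theorem 6.1 answers his question for all projective K3 surfaces, and the answer nevertheless involves only the Picard lattice.

In Section 7 we prove that the Fano threefolds with canonical Gorenstein singularities of genus $g\geq11$ are rational, except the smooth cubics. The previous general bound was $g\geq17$ [Ci].

Two ingredients are borrowed. Projection from a non-cDV point, followed by the minimal model program of [Al], was used by Prokhorov [P1] to prove rationality; see also [CF, Me]. The use of Beauville's theorem to deform away a singular curve which is not a line appears in [KLPZ], for K-semistable degenerations of $V_{22}$. We do not enumerate the deformation families arising from Theorem 3.1, and the list of lattices in Theorem 5.2 is not claimed to be irredundant.

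## 1 – Notation and background

### 1.1 – Conventions

The ground field is $\mathbf C$. A *Fano threefold* is a projective threefold $X$ with canonical Gorenstein singularities and $-K_X$ ample. Its genus is defined by $-K_X^3=2g-2$, and it is rationally connected [Zh]. The notation $X\subset \mathbf P^{g+1}$ means that $X$ is anticanonically embedded.

K3 surfaces are smooth and projective. A polarization is an ample class $L$, possibly divisible, with $L^2=2g-2$. A *root* is a class of square $-2$. A surface $S\subset\mathbf P^g$ is *extendable* if it is a hyperplane section of a threefold in $\mathbf P^{g+1}$ which is not a cone.

### 1.2 – K3 surfaces and their extensions

**(1.1)** Let $A$ be a nef class on a K3 surface $S$, with $A^2\geq4$. By [SD], $|A|$ defines a birational morphism if and only if no elliptic curve $F$ has $A\cdot F\leq2$ and $A$ is not twice a class of square $2$. The image $\bar S$ is then the contraction of the $(-2)$-curves orthogonal to $A$.

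If $(S,L)$ has genus $g\geq11$ and no elliptic curve of degree $\leq3$, then $S\subset\mathbf P^g$ is cut out by quadrics [SD]. For $g\geq 11$, the Clifford index is $>2$ if and only if there is no elliptic curve of degree $\leq4$, by [GL] and the Hodge index theorem.

**(1.2)** Suppose that $|A|$ is birational, that $f:S\to\mathbf P^1$ is an elliptic fibration with fibre $F$ and $A\cdot F=3$, and that the curves contracted by $A$ lie in fibres. Then $\bar S$ is a relative cubic in the $\mathbf P^2$-bundle $V=\mathbf P(f_*A)$. The class $K_V+\bar S$ is a multiple of the fibre and is trivial on $\bar S$, so $\bar S$ is anticanonical. Since $\deg f_*A=\frac12A^2-1$, we get
$$-K_V|_S=3A-(\tfrac12A^2-3)F.$$

**(1.3)** The spaces $H^1(S,T_S(-L))$ and $H^1(S,\Omega_S^1(L))$ are dual. They are nonzero if $L$ is very ample and $S\subset \mathbf P^g$ is extendable [Lv]. The converse holds if $g\geq11$ and the Clifford index is $>2$ [CDS].

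An extension of $S$ is an anticanonically embedded Fano threefold ([Ch], [CDS, §5]). Its singularities are isolated, and it is cut out by quadrics if $S$ is.

**(1.4)** For a smooth Fano threefold $V$, endow $\mathrm{Pic}(V)$ with the form $-K_V\cdot D\cdot D'$. Consider the polarized K3 surfaces $(S,L)$ with a primitive isometric embedding $\mathrm{Pic}(V)\to\mathrm{Pic}(S)$ sending $-K_V$ to $L$. By [Be], the general one is an anticanonical divisor in a smooth Fano threefold, with normal bundle $L$.

### 1.3 – Threefolds

**(1.5)** Let $P\in X$ be a canonical Gorenstein threefold point which is not cDV. By [Re, 2.10–2.11] there is a crepant morphism $X_1\to X$, with $X_1$ normal, of one of the following kinds:

- the blow-up of $P$;
- the blow-up with weights $(2,1,1,1)$ of $x^2+f(y,z,t)=0$, where $\operatorname{mult}f\geq4$;
- the blow-up with weights $(3,2,1,1)$ of $x^2+y^3+yf(z,t)+h(z,t)=0$, where $\operatorname{mult}f\geq4$ and $\operatorname{mult}h\geq6$.

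**(1.6)** Let $\mathcal M$ be a linear system without fixed component on a $\mathbf Q$-factorial threefold $V$. If $(V,\mathcal M)$ is terminal, then $V$ is terminal and $\mathcal M$ has finitely many base points, at which $V$ is smooth and $\mathcal M$ has multiplicity one. In particular its members are nef and Cartier. The $(K_V+\mathcal M)$-minimal model program runs in the category of such pairs. See [Al] and [P1, §2].

**(1.7)** A Fano threefold with isolated cDV points is smoothable [Na]. If $Y$ is a $\mathbf Q$-factorial projective threefold with isolated cDV points and $-K_Y$ nef and big, then its Kuranishi space is smooth and its general deformation is smooth [Mi].

## 2 – Smoothing curves of singularities

**(2.1) Theorem.** *Let $X\subset\mathbf P^{g+1}$ be a Fano threefold with only cDV points. If its singular locus contains no line, then $X$ is smoothable.*

The assumption on lines cannot be removed [Pe].

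Let $Y\to X$ be a crepant $\mathbf Q$-factorial terminalization, and let $S\subset Y$ be the preimage of a general hyperplane section $\bar S$. Then $S$ is a K3 surface in the smooth locus of $Y$, and it is the minimal resolution of $\bar S$. Put $L=-K_Y|_S$. Let $W\subset H^1(S,\Omega^1_S)$ be the span of the restrictions of divisors on $Y$.

**(2.2) Lemma.** *No root $\delta\in\mathrm{Pic}(S)$ orthogonal to $L$ lies in $W$.*

*Proof.* These roots form the orthogonal sum of the root systems of the singular points of $\bar S$. So $\delta$ is supported over a single point $p$, and $\delta\cdot e\neq0$ for some curve $e$ over $p$. As $\bar S$ is general, $p$ lies on an irreducible curve $C\subset\mathrm{Sing}(X)$, and $e$ lies on an exceptional prime divisor $E$ dominating $C$.

Since $\deg C\geq2$, there is a second point $p'\in C\cap\bar S$. Let $e'$ be a component of the fibre of $E$ over $p'$. Take a resolution of $E$ and the Stein factorization of its map to $C$. Then $e$ and $e'$ are the images of two general fibres, so they are numerically equivalent on $Y$. But $\delta\cdot e'=0$, hence $\delta\notin W$. ∎

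The next lemma is Beauville's argument [Be]. A more precise statement is [KLPZ, Thm. 3.4].

**(2.3) Lemma.** *There is a deformation $(Y_t,S_t)_{t\in T}$ of $(Y,S)$ over a smooth germ, with $Y_t$ smooth for general $t$, such that the image of the Kodaira–Spencer map in $H^1(S,T_S)$ contains $W^\perp$.*

*Proof.* Since $H^1(Y,-K_Y)=0$, the systems $|-K_{Y_t}|$ form a projective bundle over the Kuranishi space of $Y$. Let $T$ be its germ at $S$, which is smooth by (1.7). As $H^1(\mathcal O_Y)=0$, its tangent space maps onto the space $\mathrm{Ext}^1(\Omega^1_Y(\log S),\mathcal O_Y)$ of first order deformations of the pair. The sequence
$$0\to\Omega^1_Y(\log S)\to\Omega^1_Y(S)\to\Omega^1_S(S)\to0$$
gives an exact sequence
$$\mathrm{Ext}^1(\Omega^1_Y(\log S),\mathcal O_Y)\to H^1(S,T_S)\to\mathrm{Ext}^2(\Omega^1_Y,\omega_Y).$$
The last map is Serre dual to the restriction $H^1(Y,\Omega_Y^1)\to H^1(S,\Omega^1_S)$. This restriction factors through $H^{1,1}(\tilde Y)$, where $\tilde Y$ is a resolution of the finitely many singular points of $Y$. Since $h^{2,0}(\tilde Y)=0$, that space is spanned by divisors. So the image of the restriction lies in $W$, and the lemma follows. ∎

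*Proof of Theorem 2.1.* The hyperplanes defined by roots orthogonal to $L$ are locally finite in the period domain. Hence, after shrinking $T$, such a root which is algebraic on some $S_t$ is algebraic on $S$. There are finitely many of these, and by the two lemmas none stays algebraic over all of $T$. So $-K_{Y_t}|_{S_t}$ is ample for general $t$.

By Kawamata–Viehweg vanishing, the anticanonical models $X_t$ of the $Y_t$ form a flat deformation of $X$ in $\mathbf P^{g+1}$, and for general $t$ the smooth surface $S_t$ is a hyperplane section of $X_t$. The singularities of $X_t$ are therefore isolated. They are cDV, because this condition is open. By (1.7), $X_t$ lies in the closure of the locus of smooth threefolds in the Hilbert scheme, and then so does $X$. ∎

## 3 – Projection from a singular point or line

**(3.1) Theorem.** *Let $X\subset\mathbf P^{g+1}$ be a Fano threefold cut out by quadrics. Assume that $X$ has a non-cDV point, and put $r=1$; or that it has only cDV points and is singular along a line, and put $r=2$. (One of these holds if $X$ is not smoothable.)*

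*Then there are a $\mathbf Q$-factorial terminal threefold $V$, a nef Cartier divisor $M$, and sections*
$$z\in H^0(-K_V-M),\qquad m_i\in H^0(M),\qquad f_j\in H^0(-K_V)$$
*such that*
$$(zm_0:\dots:zm_{g+1-r}:f_1:\dots:f_r)$$
*maps $V$ birationally onto $X$. If $\mathcal M$ is the system spanned by the $m_i$, the pair $(V,\mathcal M)$ is terminal. Moreover one of the following holds.*

*(a) $V$ is a $\mathbf P^1$-bundle over a smooth rational surface $B$, and $M$ has degree $1$ on the fibres.*

*(b) $V$ is fibred over $\mathbf P^1$ with relative Picard number $1$, and $M$ embeds every fibre as an integral surface of minimal degree. The general fibre is a plane, a smooth quadric, or a Veronese surface.*

*(c) $V$ has Picard number $1$, and $-K_V\equiv tM$ with $t>1$.*

In case (c) the general member of $\mathcal M$ is a smooth del Pezzo surface in the smooth locus of $V$. These pairs are classified in [CF, Sa].

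Let $\Pi$ be the non-cDV point or the singular line, and let $\mathcal M_X$ be the system of hyperplane sections containing $\Pi$.

**(3.2) Lemma.** *The projection of $X$ from $\Pi$ is birational onto its image.*

*Proof.* Let $x\in X$ be general. On the span $\langle\Pi,x\rangle$, a quadratic form vanishing on $X$ is the product of the equation of $\Pi$ and a linear form. So the closure of the fibre through $x$ is a linear space. If it had positive dimension, $X$ would be covered by lines. As $X$ is canonical, their strict transforms on a resolution would have anticanonical degree $\leq1$. This is impossible for a covering family of rational curves. ∎

**(3.3) Lemma.** *There is a crepant morphism $Y\to X$, with $Y$ $\mathbf Q$-factorial, such that the strict transform $\mathcal M_Y$ of $\mathcal M_X$ makes $(Y,\mathcal M_Y)$ terminal.*

*Proof.* We construct a crepant $X_1\to X$ on which the strict transform of $\mathcal M_X$ is free, or has as base scheme one reduced smooth point. A $\mathbf Q$-factorial terminalization $Y$ of $X_1$ then has the required property.

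If $r=2$, blow up $\Pi$. Locally $X$ is a hypersurface in $\mathbf C^4$ of multiplicity $2$ along $\Pi$. So $X_1$ is locally a hypersurface in a smooth fourfold, and $\omega_{X_1}$ is the pull-back of $\omega_X$. It is normal, since a component of the conductor would have negative discrepancy over $X$.

If $r=1$, use (1.5). In the first two cases the maximal ideal of $P$ becomes invertible. In the third it does so away from the point $z=t=0$ of the exceptional divisor. Near that point put $u=x/y$, $y=u^2y'$, $z=uz'$, $t=ut'$. The equation becomes $y'^2+y'^3+\dots=0$, with $y'=-1$ at the point. So $X_1$ is smooth there, with coordinates $u,z',t'$, and the maximal ideal becomes $u\cdot(u,z',t')$. ∎

*Proof of Theorem 3.1.* The pull-back of $\mathcal M_X$ to $Y$ is $Z_Y+\mathcal M_Y$, with $Z_Y$ effective and nonzero. It has codimension $r$ in $|-K_Y|$. Thus $K_Y+\mathcal M_Y\sim-Z_Y$ is not pseudoeffective, and the program (1.6) ends with a terminal pair $(V,\mathcal M)$ and an extremal fibration $V\to B$ on which $K_V+M$ is negative.

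The map $Y\dashrightarrow V$ extracts no divisor, so $|-K_Y|$ is transformed into a subsystem of $|-K_V|$. This subsystem contains $Z+\mathcal M$ in codimension $r$, where $Z$ is the image of $Z_Y$. This gives the sections in the statement.

By Lemma 3.2, $M$ is big, hence relatively ample. So $-K_V\equiv tM$ over $B$, with $t>1$. As $V$ is rationally connected, $B$ is a point, $\mathbf P^1$, or a rational surface. If it is a point, we are in case (c).

Suppose $B$ is a surface. All fibres are curves, because the fibration is extremal. On a general fibre $-K_V$ has degree $2$, so $M$ has degree $1$. An equidimensional morphism of normal varieties, with a relatively ample line bundle and general polarized fibre $(\mathbf P^d,\mathcal O(1))$, is a projective bundle [AD, Prop. 4.10]. Since $V$ has isolated singularities, $B$ is smooth. This is case (a).

Suppose $B=\mathbf P^1$. The general fibre is a del Pezzo surface with $-K\equiv tM$, so it is $(\mathbf P^2,\mathcal O(1))$, $(\mathbf P^1\times\mathbf P^1,\mathcal O(1,1))$ or $(\mathbf P^2,\mathcal O(2))$. All fibres are irreducible, by extremality. A general member of $\mathcal M$ lies in the smooth locus and is fibred in rational curves, so it contains a section. Hence the fibres have multiplicity one, and being Cohen–Macaulay they are integral. By semicontinuity each fibre $G$ has $h^0(G,M)\geq M^2\cdot G+2$. So it has $\Delta$-genus zero, and $M$ embeds it as a surface of minimal degree [Fu, Ch. I]. This is case (b). ∎

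**(3.4) Remark.** Conversely, start from sections as in the theorem, spanning a birational system $\mathcal H\subset|-K_V|$ whose general member has Du Val singularities. Then $(V,\mathcal H)$ is canonical. On its terminal model $-K$ is nef, big and Cartier by (1.6), so the anticanonical model is a Fano threefold; cf. [Al].

## 4 – Anticanonical surfaces and double covers

**(4.1) Lemma.** *Let $V$ be a smooth rationally connected projective threefold and $S\in|-K_V|$ a K3 surface. If $L$ is very ample on $S$ and $-K_V|_S-L$ is effective, then $(S,L)$ is extendable.*

*Proof.* Let $\tilde V$ be the blow-up of $V$ along a member $\Gamma$ of $|-K_V|_S-L|$. This is a local complete intersection, possibly empty. The strict transform of $S$ is a Cartier divisor isomorphic to $S$, with normal bundle $L$.

Since $H^1(\mathcal O_{\tilde V})=0$, the system $|S|$ on $\tilde V$ is free and cuts out $|L|$. It defines a morphism to $\mathbf P^{g+1}$ under which $S$ is the scheme-theoretic preimage of a hyperplane. As $S$ is embedded, the morphism is a closed immersion over a neighbourhood of this hyperplane. The image thus has $S$ as a hyperplane section. It is rationally connected, so it is not a cone over $S$. ∎

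**(4.2) Lemma.** *Let $V$ be a $\mathbf Q$-factorial terminal projective threefold. Let $\mathcal H\subset|-K_V|$ be a system mapping $V$ birationally onto a Fano threefold $X\subset\mathbf P^{g+1}$.*

*(i) The general $\bar S\in\mathcal H$ is irreducible with Du Val singularities.*

*(ii) If $X$ has isolated singularities, the minimal resolution of $\bar S$ is the corresponding hyperplane section $S$ of $X$. If $\bar S$ is singular at a smooth point $q$ of $V$, then every member of $\mathcal H$ is singular at $q$.*

*Proof.* (i) Write the general member as $\bar S+G$, with $G$ the fixed part. Then $\bar S$ is birational to a K3 surface. On a resolution of $(V,\bar S)$ we have $H^1(K)=0$, so the holomorphic $2$-form of the strict transform of $\bar S$ is a residue. Hence $K_V+\bar S\sim-G$ is effective, and $G=0$.

The surface $\bar S$ is Cohen–Macaulay [KM, 5.25]. By adjunction, the minimal resolution of its normalization has an effective anticanonical divisor, which vanishes only if $\bar S$ is normal with Du Val singularities. It does vanish, since $p_g=1$.

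(ii) The first assertion holds because birational K3 surfaces are isomorphic. A curve contracted by $S\to\bar S$ lies in the closed set where $X\dashrightarrow V$ is not a local isomorphism. As $S$ is general, Bertini's theorem shows that this curve is $S\cap D$, for one of the finitely many prime divisors $D$ in that set. A rational map which is constant on a general hyperplane section of $D$ is constant on $D$. So the singular points of $\bar S$ are exactly the images of the divisors of $X$ contracted to points. They do not depend on $\bar S$, and the last assertion follows. ∎

**(4.3)** For a smooth rational surface $B$, let $V_B$ be the $\mathbf P^1$-bundle obtained by adding a section at infinity to the total space of $-K_B$. Let $w$ be the tautological coordinate. The sections of $-K_{V_B}$ are
$$cw^2+\alpha w+\beta,\qquad c\in\mathbf C,\quad\alpha\in H^0(-K_B),\quad\beta\in H^0(-2K_B).$$
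A K3 double cover of $B$ with ramification divisor $R$ is therefore an anticanonical divisor in $V_B$, with normal bundle $2R$. For $B=\mathbf P^2$ and $B=\mathbf F_4$, the anticanonical images of $V_B$ are Prokhorov's extremal threefolds $\mathbf P(3,1,1,1)$ and $\mathbf P(6,4,1,1)$.

**(4.4) Proposition.** *Suppose that $r=1$ and that case (a) of Theorem 3.1 holds.*

*(i) $X$ is the birational image, under an anticanonical subsystem, of $V_{B'}$ with $B'$ one of $\mathbf P^2,\mathbf F_0,\mathbf F_2,\mathbf F_3,\mathbf F_4$.*

*(ii) If $X$ has isolated singularities, its general hyperplane section $(S,L)$ is a double cover of a smooth rational surface, and $2R-L$ is effective.*

*Proof.* A section of $-K_V$ is a vertical vector field with values in $-K_B$. Fix a nonzero rational section $\theta$ of $-K_B$ and a rational fibre coordinate $y$. The section then reads $(cy^2+ay+b)\,\partial_y\otimes\theta$, with $a,b,c\in\mathbf C(B)$. Its discriminant $(a^2-4bc)\theta^2$ does not depend on these choices, so it is a regular section of $-2K_B$.

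The divisor $Z$ has degree $1$ on the fibres; put its horizontal component at $y=\infty$. This component is not fixed, so after an affine change of $y$ we have
$$zm_i=(a_iy+b_i)\,\partial_y\otimes\theta,\qquad f_1=(y^2+b)\,\partial_y\otimes\theta .$$
The discriminants of $zm_i$, $f_1$ and $f_1+zm_i$ show that $\alpha_i=a_i\theta$, $\beta=b\theta^2$ and $\beta_i=b_i\theta^2$ are regular. With $w=y\theta$, the map onto $X$ is given by
$$w^2+\beta\qquad\text{and}\qquad\alpha_iw+\beta_i .$$

Call a smooth projective model $B'$ of $B$ *admissible* if $\alpha_i,\beta_i,\beta$ are regular on it. The expressions above are then sections of $-K_{V_{B'}}$, and Lemma 4.2 applies to them.

Blowing down preserves admissibility, so we may take $B'=\mathbf P^2$, or $\mathbf F_n$ with $n\neq1$. The general member $\bar S$ is normal, so its branch curve is reduced. This excludes $n\geq5$, where every member of $|-2K|$ contains twice the negative section. This proves (i).

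For (ii), note that $S$ maps onto every admissible $B'$, so $\rho(B')\leq20$. Choose $B'$ admissible with $\rho(B')$ maximal. The surface $\bar S$ misses the section at infinity. Suppose it is singular at a point over $p\in B'$. By Lemma 4.2 all our sections are singular there. This forces $w=0$, and then $\beta,\beta_i\in\mathfrak m_p^2$ and $\alpha_i\in\mathfrak m_p$. So the blow-up of $p$ is admissible, a contradiction.

Thus $\bar S=S$ is a smooth double cover of $B'$. Our sections cut out on it a subsystem of $|2R|$ with moving part $|L|$. ∎

## 5 – Extendable K3 surfaces

**(5.1)** A pair $(\Lambda,L)$, consisting of a lattice and a vector in it, is *basic* if it is isomorphic to one of the following.

**(A)** $(\mathrm{Pic}(V),-K_V)$, where $V$ is a smooth Fano threefold.

**(B)** $(\mathrm{Pic}(S),L)$, where the polarized K3 surface $(S,L)$ is a double cover of a smooth rational surface, with ramification divisor $R$, and $2R-L$ is effective.

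**(C)** $(\mathrm{Pic}(S),L)$, where the polarized K3 surface $(S,L)$ is as follows. It is the minimal resolution of an anticanonical surface, with at worst $A_1$ and $A_2$ points, in a threefold $V$ which is $\mathbf P^3$ or a $\mathbf P^2$-bundle over $\mathbf P^1$. Moreover
$$L=(-K_V-Z)|_S-\ell,\qquad\text{and}\qquad Z|_S-\ell\ \text{ is effective}.$$
Here $\ell$ is the reduced exceptional divisor, and $Z$ is the class of a plane, respectively a class of degree one on the fibres.

The zero divisor counts as effective. We say that the surfaces above are *of type* (B) or (C).

**(5.2) Theorem.** *Let $(S,L)$ be a polarized K3 surface of genus $g\geq11$ with no elliptic curve of degree $\leq4$. The following are equivalent:*

*(i) $S\subset\mathbf P^g$ is extendable;*

*(ii) $H^1(S,\Omega^1_S(L))\neq0$;*

*(iii) $L$ lies in a primitive sublattice $\Lambda\subset\mathrm{Pic}(S)$ such that $(\Lambda,L)$ is basic.*

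We first check that types (B) and (C) can be read off the lattice.

**(5.3) Lemma.** *Let $(S',L')$ and $(S,L)$ be polarized K3 surfaces, and $\varphi:\mathrm{Pic}(S')\to\mathrm{Pic}(S)$ a bijective isometry with $\varphi(L')=L$. If $(S',L')$ is of type (B) or (C), then so is $(S,L)$.*

*Proof.* Since $\varphi$ preserves one ample class, it preserves ample, nef and effective classes, as well as the classes of $(-2)$-curves and of elliptic curves.

In type (C), let $A$ be the restriction to $S'$ of the plane class, or of a very ample class of degree one on the fibres. By (1.1) and (1.2), $\varphi(A)$ maps $S$ onto an anticanonical surface in a threefold of the same kind, with the same singularities. The classes $-K_V|_S$, $Z|_S$ and $\ell$ correspond under $\varphi$, so $(S,L)$ is of type (C).

In type (B), let $\Lambda_0\subset\mathrm{Pic}(S')$ be the invariant lattice of the involution. It is $2$-elementary and contains an ample class $a$. The map equal to $1$ on $\varphi(\Lambda_0)$ and to $-1$ on its orthogonal complement is therefore a Hodge isometry of $H^2(S,\mathbf Z)$ fixing an ample class. By the Torelli theorem it comes from an involution of $S$. We must show that its fixed curve has class $\varphi(R')$.

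The primitive embedding of $\Lambda_0$ in the K3 lattice is unique up to isometry. This follows from [Ni, Thms. 3.6.2–3.6.3] if $\Lambda_0^\perp$ is indefinite; otherwise $\Lambda_0^\perp=\langle2\rangle^{\oplus2}$ and it is immediate. The marked K3 surfaces on which $\Lambda_0$ is algebraic and $a$ is ample are parametrized by the complement of a locally finite union of hyperplanes in the period domain of $\Lambda_0^\perp$. This space has two components, exchanged by complex conjugation. The involution exists on the whole family, and the class in $\Lambda_0$ of its fixed curve is locally constant and unchanged by conjugation. Hence $R=\varphi(R')$. In particular $R\neq0$, so the quotient is rational, and $2R-L$ is effective. ∎

**(5.4) Lemma.** *In Theorem 3.1, suppose that $X$ has isolated singularities, so that $r=1$. Let $(S,L)$ be a general hyperplane section and $\bar S\in|-K_V|$ its image. Then:*

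*(i) $\bar S$ has at worst $A_1$ and $A_2$ points, and $L=M|_S-\ell$, where $\ell$ is the reduced exceptional divisor;*

*(ii) $Z|_S-\ell$ is effective;*

*(iii) $V$ is Gorenstein.*

*Proof.* The hyperplanes through the point $\Pi$ cut out the complete system $|L|$ on $S$. Hence the pull-back of $\mathcal M$ to $S$ is $\Delta+|L|$, where $\Delta\geq0$ lies over the base points of $\mathcal M$. Every curve $e$ contracted by $S\to\bar S$ satisfies
$$\Delta\cdot e=-L\cdot e<0 .$$
So each singular point $q$ of $\bar S$ is a base point of $\mathcal M$. By (1.6), $V$ and the general member $M$ are smooth at $q$.

Let $\Delta_q$ be the part of $\Delta$ over $q$, and $\Theta$ the fundamental cycle. Since $M$ is smooth and $\bar S$ is singular at $q$, the equation of $M$ does not lie in $\mathfrak m_{\bar S,q}^2$. By [Ar, Thm. 4], this means $\Delta_q\not\geq2\Theta$.

If $q$ is an $A_1$ point, it follows that $\Delta_q=\Theta$. Otherwise $\Theta\cdot e\geq-1$ for every curve $e$ over $q$, so $(\Delta_q-\Theta)\cdot e\leq0$ for all of them. A cycle with this property is zero or at least $\Theta$, so again $\Delta_q=\Theta$. Thus $\Theta$ is negative on every curve over $q$, which happens only for $A_1$ and $A_2$. This proves (i).

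By Lemma 4.2, $Z+M$ is singular at $q$. Hence $q\in Z$, which gives (ii).

For (iii), $K_V$ is Cartier outside $\bar S$ and at the singular points of $\bar S$. At a smooth point of $\bar S$, take the local index one cover of $V$. The preimage of $\bar S$ is a Cartier divisor in a Cohen–Macaulay threefold, so its punctured germ is connected. It is an étale cover of the punctured germ of $\bar S$, which is simply connected. So the index is one. ∎

*Proof of Theorem 5.2.* The equivalence of (i) and (ii) is (1.3).

Assume (iii). There are arbitrarily small deformations $(S_t,L_t)$ of $(S,L)$ with Picard lattice $\Lambda$, and $L_t$ is very ample. By (1.3) and semicontinuity, it suffices to show that a very general one is extendable. In case (A) this is (1.4). In the other cases $(S_t,L_t)$ is of type (B) or (C) by Lemma 5.3, and we apply Lemma 4.1. For type (B) we use the threefold $V_B$ of (4.3). For type (C) we use the blow-up of $V$ at the singular points of the anticanonical surface. It contains $S_t$ as an anticanonical divisor, with normal bundle
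$$-K_V|_{S_t}-2\ell=L_t+(Z|_{S_t}-\ell).$$

Assume (i), and let $X$ be an extension. By (1.3) it is a Fano threefold with isolated singularities, cut out by quadrics.

Suppose first that all its points are cDV. By (1.7) it has a smoothing $X_t$ over a disc, with smooth hyperplane sections $S_t$ specializing to $S$. By the Lefschetz theorem, $\mathrm{Pic}(X_t)$ is a primitive sublattice of $H^2(S_t,\mathbf Z)=H^2(S,\mathbf Z)$. It is of type $(1,1)$ on a nonempty open subset of the disc, hence at $t=0$. This gives a lattice as in (A).

Suppose now that $X$ has a non-cDV point. The Picard lattice of a very general hyperplane section embeds primitively in that of $S$, preserving the polarization, and its Clifford index is again $>2$. So we may assume that $S$ is very general. We go through the cases of Theorem 3.1, using Lemma 5.4.

In case (a), $(S,L)$ is of type (B) by Proposition 4.4.

In case (b), the fibres cut on $S$ elliptic curves of degree $3$, $4$ or $6$. So the general fibre is a Veronese surface. The divisor $Z\sim-K_V-M$ is Cartier and relatively ample, and it restricts to $\mathcal O_{\mathbf P^2}(1)$ on the general fibre. Hence $V$ is a $\mathbf P^2$-bundle [AD, Prop. 4.10], and $(S,L)$ is of type (C).

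In case (c), $V$ is a Gorenstein Fano threefold of index at least $2$, and $h^0(V,M)\geq g+1\geq12$. If the index were $2$, the general $M$ would be a del Pezzo surface with normal bundle $-K_M$, giving $h^0(V,M)\leq11$. So $V$ is $\mathbf P^3$ or a quadric $Q$ [IP, Thm. 3.1.14]. The bound on $h^0$ leaves $(\mathbf P^3,\mathcal O(3))$, which gives type (C), and $(Q,\mathcal O(2))$.

In the last case $L=2h-\ell$, with $h^2=6$, $h\cdot\ell=0$ and $\ell^2=-2n$, where $n$ is the number of singular points of $\bar S$. Since $L^2\geq20$, we have $n\leq2$.

- If $n=0$, then $\mathbf Zh$ is the lattice of a cubic threefold.
- If $n=1$, then $\mathbf ZL$ is the lattice of a prime Fano threefold of genus $12$.
- If $n=2$, put $E=h+\ell$, so that $h\cdot E=6$, $E^2=2$ and $L=3h-E$. Then $\mathbf Zh\oplus\mathbf Z\ell$ is the lattice of the blow-up of a quadric along a curve of degree $6$ and genus $2$, which is family 2-13 of Mori and Mukai.

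These three lattices have no proper even overlattice, so they are primitive in $\mathrm{Pic}(S)$. ∎

**(5.5) Remark.** The locus defined by (ii) is Zariski closed, and by (iii) it is a countable union of closed Noether–Lefschetz loci. It is therefore a finite union of them. Since $g\leq37$ by [P2], finitely many basic pairs suffice in the theorem.

If $\mathrm{Pic}(S)=\mathbf Zh$ and $L=kh$, the theorem gives the following values of $(h^2,k)$, in agreement with [To, CD1, CD2]:

- (A): $(22,1)$, $(6,2)$, $(8,2)$, $(10,2)$, $(6,3)$, $(4,4)$;
- (B): $(2,4)$, $(2,5)$, $(2,6)$;
- (C): $(4,3)$.

## 6 – Bott vanishing on K3 surfaces

A smooth projective variety satisfies *Bott vanishing* if $H^j(\Omega^i(L))=0$ for all $j>0$, all $i\geq0$ and all ample $L$. On a K3 surface, Kodaira–Akizuki–Nakano vanishing leaves only the groups $H^1(S,\Omega^1_S(L))$.

**(6.1) Theorem.** *A K3 surface $S$ fails Bott vanishing if and only if it has an ample class $L$ with one of the following properties:*

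*(i) $L^2\leq18$;*

*(ii) $L\cdot F\leq4$ for some elliptic curve $F$;*

*(iii) $L$ lies in a primitive sublattice $\Lambda\subset\mathrm{Pic}(S)$ with $(\Lambda,L)$ basic.*

*In particular, Bott vanishing for $S$ depends only on the isometry class of $\mathrm{Pic}(S)$.*

In case (ii) the nonvanishing may occur for a class other than $L$. This case is the object of the next statement.

**(6.2) Proposition.** *If $S$ has an ample class of degree $\leq4$ on an elliptic curve, then $S$ fails Bott vanishing.*

*Proof.* Among the pairs $(L,F)$ with $L$ ample and $F$ elliptic, choose one with $d=L\cdot F$ minimal, and then with $L^2$ minimal. Since $\chi(\Omega^1_S(L))=L^2-20$, we may assume $L^2\geq20$.

The class $L-F$ lies in the positive cone, and by minimality it is not ample. So there is a $(-2)$-curve $\sigma$ with $0<a\leq m$, where $a=L\cdot\sigma$ and $m=F\cdot\sigma$. By the Hodge index theorem the Gram determinant of $L,F,\sigma$ is nonnegative, that is,
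$$m^2L^2\leq2d^2+2dam .$$
As $L^2\geq20$ and $d\leq4$, this forces $a=m=1$ and $d\in\{3,4\}$. So $L$ is very ample by (1.1), and $\sigma$ is a line and a section of the fibration $f:S\to\mathbf P^1$ defined by $F$.

*The case $d=3$.* By (1.2), $S$ is anticanonical in a $\mathbf P^2$-bundle $V$, and $-K_V|_S-L=2L-(g-4)F$. The class $2L-(g-4)F-2\sigma$ has square $8$ and degree $4$ on $F$, so it is effective. We conclude by Lemma 4.1 and (1.3).

*The case $d=4$.* By minimality of $d$, no class $L-\sigma+kF$ is ample, so $L-\sigma$ is not $f$-ample. Hence some component $c$ of a fibre has $L\cdot c\leq\sigma\cdot c\leq1$. In other words, some fibre contains a line meeting $\sigma$.

Every fibre has degree $4$ and arithmetic genus $1$, and spans a $\mathbf P^3$. As $S$ is cut out by quadrics, every fibre is a complete intersection of two quadrics. Put $\mathcal E=f_*L$, and let $\mathcal B\subset\mathrm{Sym}^2\mathcal E$ be the rank $2$ bundle of these quadrics. Then $S\subset P=\mathbf P(\mathcal E)$ has normal bundle $f^*\mathcal B^\vee(2L)$. Riemann–Roch and adjunction give
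$$\deg\mathcal E=g-3,\qquad\deg\mathcal B=g-5 .$$

By relative duality, the map $R^1f_*\mathcal O_S(-L)\to\mathcal E^\vee\otimes R^1f_*\mathcal O_S$ from the Euler sequence is an isomorphism. Hence $f_*(T_P|_S(-L))=\mathcal E^\vee$. The normal sequence now embeds in $R^1f_*T_S(-L)$ the cokernel $\mathcal Q$ of
$$q:\mathcal E^\vee\to\mathcal E\otimes\mathcal B^\vee,\qquad v\mapsto\big(Q\mapsto Q(v,\cdot)\big).$$
The map $q$ is injective, since a general fibre lies on a smooth quadric. By the Leray sequence, it suffices to prove that $H^0(\mathcal Q)\neq0$.

Let $\mathcal T_1\subset\mathcal T_2\subset\mathcal E^\vee$ be the subbundles given by the point of $\sigma$ in each fibre and by the tangent line to the fibre at that point. Then $\mathcal T_1=\mathcal O(-1)$ and $\mathcal T_2/\mathcal T_1=N_{\sigma/S}\otimes\mathcal T_1=\mathcal O(-3)$. The annihilator $\mathcal T_2^\perp\subset\mathcal E$ has degree $g-7$. Thus
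$$\chi(\mathcal T_2)=-2,\qquad\chi(\mathcal T_2^\perp\otimes\mathcal B^\vee)=0 .$$
By definition of the tangent line, $q^{-1}(\mathcal T_1^\perp\otimes\mathcal B^\vee)=\mathcal T_2$, and $q$ induces a map
$$\mathcal T_2/\mathcal T_1\to(\mathcal T_1^\perp/\mathcal T_2^\perp)\otimes\mathcal B^\vee .$$
This map restricts the quadrics to the tangent line, so it vanishes exactly where that line lies in the fibre. It is therefore nonzero and has a zero. The saturation of its image is then a line bundle of degree $\geq-2$.

Let $\mathcal G\subset\mathcal T_1^\perp\otimes\mathcal B^\vee$ be the preimage of this line bundle. Then $\chi(\mathcal G)\geq-1$. So $\mathcal G/q(\mathcal T_2)$ is a subsheaf of $\mathcal Q$ with Euler characteristic $\geq1$, and it has a nonzero section. ∎

*Proof of Theorem 6.1.* Bott vanishing fails in case (i) by Riemann–Roch, and in case (ii) by Proposition 6.2. If no ample class satisfies (i) or (ii), then Theorem 5.2 applies to every ample class and gives the criterion. For the last assertion, an isometry between Picard lattices can be corrected by a sign and by reflections so as to preserve ample cones. It then preserves the three conditions. ∎

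**(6.3) Corollary.** *If $\mathrm{Pic}(S)$ represents none of the integers $2,4,\dots,18,22$, then $S$ satisfies Bott vanishing. The converse holds if $S$ contains no $(-2)$-curve.*

*Proof.* We show that each case of Theorem 6.1 produces one of these integers. Case (i) is clear. An isotropic class $F$ and a class $D$ with $1\leq D\cdot F\leq4$ give a class $D+kF$ of square between $2$ and $8$. This covers case (ii), and type (C) for $\mathbf P^2$-bundles. The other lattices of types (B) and (C) represent $2$ or $4$.

By Mori and Mukai [IP, Ch. 7], a smooth Fano threefold is obtained by successively blowing up curves, either from a Fano threefold of Picard number one or from a conic bundle over $\mathbf P^2$ or $\mathbf P^1\times\mathbf P^1$. Pull-back under these blow-ups is isometric. In the first case the generator has square in our list, and in the second $2$ or $4$ is represented.

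If there is no $(-2)$-curve, every class of positive square is ample up to sign. A class of square $22$ spans a primitive lattice as in (A). This gives the converse. ∎

## 7 – Rationality of singular Fano threefolds

**(7.1) Theorem.** *A Fano threefold with canonical Gorenstein singularities of genus $g\geq11$ is rational, or is a smooth cubic threefold.*

The blow-up of a smooth cubic along a line has genus $10$, so the bound is sharp. When $|-K_X|$ is very ample and $X$ has a non-cDV point, the result is due to Prokhorov [P1].

*Proof.* The Fano threefolds which are not anticanonically embedded as intersections of quadrics are listed in [PCS, Thms. 1.4–1.6]. In the notation used there, those of degree $\geq20$ are $H_{29}$, the $H_i$ with $i\geq32$, some $T_j$ with $j\geq24$, and $B_4^{11},B_4^{12}$. The last two are by construction birational to threefolds of types $H_{46}$ and $H_{47}$. All of these are rational by [PCS, Prop. 1.10]. So let $X\subset\mathbf P^{g+1}$ be cut out by quadrics.

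Suppose that Theorem 3.1 applies. In case (a), $V$ is rational, and in case (b) it is rational by Tsen's theorem. In case (c), a nonrational $V$ has $\dim|M|\leq4$ by [CF] (see [P1, §2]), whereas here $\dim|M|\geq g-1$. So $X$ is rational.

Otherwise $X$ is smoothable by Theorem 2.1. A rationally connected threefold which is a specialization of rational threefolds is rational [dFF]. The only nonrational smooth Fano threefolds of degree $\geq20$ are the cubics [IP, Ch. 12]. So if $X$ is not rational, the threefolds $X_t$ in the proof of Theorem 2.1 smooth to cubics, for general $t$ near $0$.

In a smoothing of a threefold with isolated hypersurface singularities, the Milnor fibres are $2$-connected, so $H^2(-,\mathbf Z)$ is constant. For all the threefolds involved here this group is the Picard group. Hence $K_{X_t}$ is divisible by $2$, and so is its pull-back $K_{Y_t}$. The same argument, applied to the smoothing $Y_t$ of $Y$, shows that $K_Y$ is divisible by $2$.

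By the base point free theorem, $-K_X=2A$ with $A$ Cartier and $A^3=3$. So $X$ is a cubic hypersurface [Fu, Ch. I]. If it is singular, then either it has a double point or it is a cone over a rational surface, and in both cases it is rational. Hence $X$ is smooth. ∎

## References

[Al] V. Alexeev, *General elephants of Q-Fano 3-folds*, Compositio Math. 91 (1994).

[AD] C. Araujo, S. Druel, *On codimension 1 del Pezzo foliations on varieties with mild singularities*, Math. Ann. 360 (2014).

[ABS] E. Arbarello, A. Bruno, E. Sernesi, *On hyperplane sections of K3 surfaces*, Algebr. Geom. 4 (2017).

[Ar] M. Artin, *On isolated rational singularities of surfaces*, Amer. J. Math. 88 (1966).

[Be] A. Beauville, *Fano threefolds and K3 surfaces*, The Fano Conference, Turin, 2004.

[CF] F. Campana, H. Flenner, *Projective threefolds containing a smooth rational surface with ample normal bundle*, J. reine angew. Math. 440 (1993).

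[Ch] I. Cheltsov, *Singularities of 3-dimensional varieties admitting an ample effective divisor of Kodaira dimension zero*, Math. Notes 59 (1996).

[Ci] C. Ciliberto, *On the rationality of certain Fano threefolds*, arXiv:2306.04486.

[CD1] C. Ciliberto, T. Dedieu, *Double covers and extensions*, arXiv:2008.03109.

[CD2] C. Ciliberto, T. Dedieu, *K3 curves with index k > 1*, arXiv:2012.10642.

[CDS] C. Ciliberto, T. Dedieu, E. Sernesi, *Wahl maps and extensions of canonical curves and K3 surfaces*, J. reine angew. Math. 761 (2020).

[CLM] C. Ciliberto, A. F. Lopez, R. Miranda, *Classification of varieties with canonical curve section via Gaussian maps on canonical curves*, Amer. J. Math. 120 (1998), and corrigendum.

[dFF] T. de Fernex, D. Fusi, *Rationality in families of threefolds*, Rend. Circ. Mat. Palermo 62 (2013).

[Fu] T. Fujita, *Classification theories of polarized varieties*, Cambridge Univ. Press, 1990.

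[GL] M. Green, R. Lazarsfeld, *Special divisors on curves on a K3 surface*, Invent. Math. 89 (1987).

[IP] V. Iskovskikh, Yu. Prokhorov, *Fano varieties*, Encyclopaedia Math. Sci. 47, Springer, 1999.

[JR] P. Jahnke, I. Radloff, *Gorenstein Fano threefolds with base points in the anticanonical system*, Compos. Math. 142 (2006).

[KLPZ] A.-S. Kaloghiros, Y. Liu, A. Petracci, J. Zhao, *The boundary of K-moduli of prime Fano threefolds of genus twelve*, arXiv:2603.29827.

[Ka] I. Karzhemanov, *On Fano threefolds with canonical Gorenstein singularities*, arXiv:0805.3927.

[KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.

[Lv] S. Lvovski, *Extensions of projective varieties and deformations I, II*, Michigan Math. J. 39 (1992).

[Me] M. Mella, *#-minimal models of uniruled 3-folds*, Math. Z. 242 (2002).

[Mi] T. Minagawa, *Deformations of weak Fano 3-folds with only terminal singularities*, Osaka J. Math. 38 (2001).

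[Mu] S. Mukai, *New developments in the theory of Fano threefolds: vector bundle method and moduli problems*, Sugaku Expositions 15 (2002).

[Na] Y. Namikawa, *Smoothing Fano 3-folds*, J. Algebraic Geom. 6 (1997).

[Ni] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).

[Pe] A. Petracci, *Some examples of non-smoothable Gorenstein Fano toric threefolds*, Math. Z. 295 (2020).

[P1] Yu. Prokhorov, *A remark on Fano threefolds with canonical Gorenstein singularities*, The Fano Conference, Turin, 2004; arXiv:math/0312012.

[P2] Yu. Prokhorov, *On the degree of Fano threefolds with canonical Gorenstein singularities*, Sb. Math. 196 (2005).

[PCS] V. Przyjalkowski, I. Cheltsov, K. Shramov, *Hyperelliptic and trigonal Fano threefolds*, Izv. Math. 69 (2005).

[Re] M. Reid, *Canonical 3-folds*, Journées de géométrie algébrique d'Angers, 1980.

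[SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).

[Sa] T. Sano, *Classification of non-Gorenstein Q-Fano d-folds of Fano index greater than d − 2*, Nagoya Math. J. 142 (1996).

[To] B. Totaro, *Bott vanishing for algebraic surfaces*, Trans. Amer. Math. Soc. 373 (2020).

[Zh] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. reine angew. Math. 590 (2006).
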